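\documentclass[12pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{eg}{Example}
\newtheorem{rmk}{Remark}

\newcommand{\qbin}[2]{\begin{bmatrix}{#1}\\ {#2}\end{bmatrix}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\Zinv}{Z^{\mathrm{inv}}}
\newcommand{\MMR}{\mathrm{MMR}}
\newcommand{\lk}{\operatorname{lk}}

\title{Inverted state sums, Heegaard diagrams, and fibered links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
S. Park conjectured that the Melvin-Morton-Rozansky expansion of any fibered knot can be re-summed into a Gukov-Manolescu series $F_K(x,q)$ whose coefficients are Laurent polynomials in $q$. We prove this for all fibered links, and more generally for every fibered face of every link complement, by defining inverted state sums on Heegaard diagrams. We show that the resulting series recovers the ADO invariants at all roots of unity, and we prove Park's conjecture that for fibered links it is a count of flow loops. We also show that for general knots a re-summation into a Laurent series in $x$ need not exist.
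\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The $q$-series $\hat Z$ of \cite{GPPV} is expected to be an invariant of $3$-manifolds, but it still has no general definition. Gukov and Manolescu \cite{GM} proposed to construct it first for knot complements. Their starting point is the Melvin-Morton-Rozansky (MMR) expansion \cite{MM,BNG,R98} of the reduced colored Jones polynomials,
\begin{equation}\label{eq:MMRknot}
J_{K,n}(q)=\sum_{j\geq 0}\frac{P_{K,j}(x)}{\Delta_K(x)^{2j+1}}(q-1)^j\bigg\vert_{x=q^n},\qquad P_{K,j}\in\Z[x+x^{-1}].
\end{equation}
They conjectured that the right-hand side, multiplied by $x^{\frac12}-x^{-\frac12}$ and expanded in powers of $x$, re-sums to a series $F_K(x,q)$ with integer coefficients.

Park \cite{P21} proved this for homogeneous braid links by inverting the $R$-matrix state sum. He conjectured that for every fibered knot the coefficients of $F_K$ are Laurent polynomials in $q$ (\cite[Conjecture 1]{P21}, restated in \cite{P26}). His method applies whenever one can find a ``nice'' braid, meaning one on which some inverted state sum converges. Orland, San Mart\'in Su\'arez, Saunders-A'Court and Svoboda \cite{OSSS} found such braids for all fibered knots up to 12 crossings. Passaro and San Mart\'in Su\'arez \cite{PS} showed that a link can have several such series, and conjectured that there is one for each fibered face of the Thurston norm ball. In another direction, Park \cite{P26} defined a count of flow loops $\Phi_L$ for fibered links, conjectured that it re-sums the MMR expansion, and proved this for homogeneous braid knots. To our knowledge, the existence of $F_K$ for a general fibered knot has remained open.

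In this paper we construct the series for every fibered link and every fibered face (Theorem \ref{thm:main}), and we prove the flow loop conjecture (Theorem \ref{thm:flow}). We do not look for a nice braid. Instead we define the inverted state sum on an arbitrary Heegaard diagram, and observe that it converges on the diagram given by a fibration. The difficulty is that the Heegaard moves from a braid to that diagram pass through divergent sums. The way around it is already visible for the geometric series:
\[
(1-z^r)\sum_{n\geq 0}z^n\;=\;\sum_{n=0}^{r-1}z^n\;=\;-(1-z^r)\sum_{n<0}z^n .
\]
The two infinite series live in different rings, but both are determined by the polynomial in the middle. Likewise, when $q$ is an $r$-th root of unity, each of our state sums is a finite sum divided by a determinant. The finite sums are invariant under Heegaard moves, and letting $r$ run over the primes gives back the expansion at $q=1$.

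Several ingredients come from earlier work. Inversion is due to Park, and the use of a determinant to sum each order in $q-1$ is due to Rozansky \cite{R98}. Factorization at roots of unity was proved for the unified invariant of a knot by Willetts \cite{Wil} and Martel-Willetts \cite{MW}, and was conjectured for $F_K$ in \cite{GHNPPS}. Our finite sums are in the spirit of Kuperberg's invariants \cite{Kup} and their sutured version \cite{LN}, and their exponents are modeled on Lipshitz's index formula \cite{Lip}.

\subsection*{Organization of the paper}
Section \ref{sec:main} defines the state sums and proves the main theorem. Section \ref{sec:flow} identifies the result with the flow loop count. Section \ref{sec:beyond} concerns non-fibered knots. There we show that no Heegaard diagram gives a convergent sum, and that for some knots the MMR expansion has no re-summation as a Laurent series in $x$ (Theorem \ref{thm:counter}).

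\subsection*{Notations}
We put $h=q-1$ and
\[
(y;q)_n=\prod_{k=0}^{n-1}(1-q^ky),\quad (q)_n=(q;q)_n,\quad
\qbin{n}{k}_q=\frac{(q)_n}{(q)_k(q)_{n-k}},\quad
[n]!=\prod_{k=1}^n\frac{q^{\frac k2}-q^{-\frac k2}}{q^{\frac12}-q^{-\frac12}}.
\]
The letter $\zeta$ denotes a primitive $r$-th root of unity, $r\geq2$. Throughout, $L=L_1\cup\dots\cup L_\ell\subset S^3$ is an oriented link with exterior $X$ and meridians $\mu_i$. Monomials in $x=(x_1,\dots,x_\ell)$ are identified with classes in $H_1(X)$ by $x_i=[\mu_i]$, and $x^r=(x_1^r,\dots,x_\ell^r)$. A class $\eta\in H^1(X;\Z)$ gives each monomial an $\eta$-degree. For a ring $R$, we write $R((x))_\eta$ for the ring of formal series having finitely many terms below any given $\eta$-degree. The symbol $\doteq$ means equality up to a sign and a monomial in $q$ and $x$, possibly with fractional exponents.

\section{Inverted state sums on Heegaard diagrams}\label{sec:main}

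\subsection{Sums over circulations}
All our infinite sums have the following form. Let $G$ be a finite directed graph, with loops and multiple edges allowed. A \emph{circulation} $\nu$ assigns an integer $\nu_p\geq0$ to each edge $p$, so that at each vertex $v$ the incoming and the outgoing values have the same sum $\nu(v)$. Put $|\nu|=\sum_p\nu_p=\sum_v\nu(v)$.

Let $E$ be an integer-valued polynomial of degree at most $2$ on $H_1(G;\Z)$, with $E(0)=0$ and quadratic part $Q$. Then $E(\nu+\nu')-E(\nu)-E(\nu')$ is an integral symmetric bilinear form with diagonal $2Q$, so $\sigma(\nu)=(-1)^{2Q(\nu)}$ is a character. With one variable $t_p$ per edge, define
\[
\Theta(t,q)=\sum_{\nu}q^{E(\nu)}\,\frac{\prod_v(q)_{\nu(v)}}{\prod_p(q)_{\nu_p}}\,t^\nu\;\in\;\Z[q^{\pm1}][[t]].
\]
The fraction is a product of $q$-multinomial coefficients, one for the edges leaving each vertex. Let $T_{vv'}$ be the sum of the $t_p$ over the edges from $v$ to $v'$. Let $\Theta_\zeta(t)$ be the finite sum of the terms with all $\nu(v)<r$, evaluated at $q=\zeta$.

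\begin{lem}\label{lem:circ}
\begin{enumerate}
\item $\Theta(t,1)=1/\det(I-T)$, and the coefficient of $h^j$ in $\Theta$ lies in $\det(I-T)^{-2j-1}\,\Z[t]$.
\item $\displaystyle \Theta(t,\zeta)=\Theta_\zeta(t)\sum_\nu\sigma(\nu)^{r-1}\frac{\prod_v\nu(v)!}{\prod_p\nu_p!}\,t^{r\nu}$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim of (1) is MacMahon's master theorem. For $q=e^\hbar$, the coefficient of $\hbar^j$ in $\log\big((q)_n/(n!(-\hbar)^n)\big)$ is a polynomial in $n$ of degree at most $j+1$. Hence the coefficient of $h^j$ in the $\nu$-th term of $\Theta$ is the value of that term at $q=1$, times a polynomial $f_j(\nu)$ of degree at most $2j$. Summing over $\nu$ gives $f_j(t\partial_t)\det(I-T)^{-1}$, which is a polynomial divided by $\det(I-T)^{2j+1}$. The numerator is integral because $\Theta$ is.

For (2), write $\nu=\nu'+r\nu''$ with $0\leq\nu'_p<r$. By the $q$-Lucas theorem, the $\nu$-th term vanishes at $\zeta$ unless the outflow of $\nu'$ at every vertex is less than $r$. In that case each $q$-multinomial coefficient is the $\zeta$-multinomial coefficient of $\nu'$ times the ordinary one of $\nu''$. The inflow of $\nu'$ at a vertex is non-negative and congruent to the outflow modulo $r$, so it is at least the outflow. The totals agree, so equality holds at every vertex, and $\nu'$ and $\nu''$ are circulations. Finally,
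\[
E(\nu'+r\nu'')\equiv E(\nu')+\tbinom r2\,2Q(\nu'')\pmod r,\qquad \zeta^{\binom r2}=(-1)^{r-1}.\qedhere
\]
\end{proof}

\subsection{The $R$-matrix state sum}\label{subsec:R}
Present $L$ as the closure of an upward braid whose left-most strand belongs to $L_1$, and leave that strand open. Assign a spin in $\Z_{\geq0}$ to each segment, with spin $0$ on the two open ends. At a crossing of sign $\epsilon$, let the spin change from $o$ to $o'$ along the over-strand and from $s$ to $s'$ along the under-strand, where $o-o'=s'-s=k\geq0$. Let $y'$ and $y$ be the variables of the over- and under-strand. For $\epsilon=1$, the large-color $R$-matrix of \cite[Section 2.1]{P21}, divided by its value at zero spins, is
\begin{equation}\label{eq:R}
q^{so'+\frac{s+o'}{2}}\;y^{-o'}\big(y^{2o'+k}y'^{\,-2s-k}\big)^{\frac14}\qbin{o}{k}_q(q^{s+1}y^{-1};q)_k .
\end{equation}
For $\epsilon=-1$ one inverts $q$, $y$ and $y'$. With the same normalization, the closure contributes $q^{-\mathsf n}$, where $\mathsf n$ is the total spin at the bottom of the braid. We write $W_0$ for the monomial we have divided out, that is, the weight of the zero state.

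Let $n_i$ and $y_i$ be the spin and the variable in position $i$ at a given height. Across a crossing, $\sum_i i\,n_i$ changes by $\epsilon(o'-s)$, and $\prod_{i<j}y_i^{n_j}y_j^{-n_i}$ is multiplied by $(y^{2o'+k}y'^{\,-2s-k})^\epsilon$. Both quantities are the same at the top and the bottom. So the fourth roots in \eqref{eq:R} can be dropped, and
\begin{equation}\label{eq:telescope}
\sum_{\text{crossings}}\epsilon(o'-s)=0 .
\end{equation}
Expand $(q^{s+1}y^{-1};q)_k$ by the $q$-binomial theorem. For the term in $y^{-b}$, put $a=k-b$ and $c=o'+b$. We have
\[
so'+\tfrac{s+o'}2+b(s+1)+\tbinom b2+\tfrac{o'a+o'b+ab}{2}=\tfrac{c(s+s'+1)+s}{2}.
\]
Together with \eqref{eq:telescope}, this shows that the state sum is the sum of
\begin{equation}\label{eq:W}
W=q^{-\mathsf n}\prod_{\text{crossings}}(-1)^b\,\frac{[o]!}{[o']!\,[a]!\,[b]!}\,\Big(q^{\frac{c(s+s'+1)+o'}{2}}\,y^{-c}\Big)^{\epsilon}
\end{equation}
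over all \emph{states}, meaning all choices of spins and of splittings $k=a+b$.

States are circulations on a graph whose vertices are the segments other than the open ends. Each crossing gives four edges, carrying $s,o',a,b$, to which we give the weights $1,y^{-\epsilon},1,-y^{-\epsilon}$. By \eqref{eq:R} and \eqref{eq:telescope} the exponent of $q$ is integer-valued. Hence $\sum W\tau^{|\nu|}$ is a specialization of a series $\Theta$, in which $t_p$ is $\tau$ times the weight of $p$. Write $\nabla(x,\tau)$ for $\det(I-T)$. Lemma \ref{lem:circ} gives
\[
\sum W\tau^{|\nu|}=\sum_{j\geq0}\frac{P_j(x,\tau)}{\nabla(x,\tau)^{2j+1}}h^j,\qquad P_j\in\Z[x^{\pm1},\tau].
\]
The determinant $\nabla(x):=\nabla(x,1)$ is a minor of the Alexander matrix. Thus $\nabla\doteq\Delta_L$ for knots, and $\nabla\doteq(1-x_1)\Delta_L$ for $\ell\geq2$. When it is non-zero, the \emph{MMR expansion} is
\[
\MMR_L=W_0\sum_{j\geq0}\frac{P_j(x,1)}{\nabla(x)^{2j+1}}h^j .
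\]
This is Rozansky's order-by-order summation \cite{R98,R99}, as used in \cite{P21,PS}; the variable $\tau$ only rescales the parameters of his parametrized $R$-matrices. For knots it is the right-hand side of \eqref{eq:MMRknot}.

We write $N_\zeta(x)$ for the sum of $W\vert_{q=\zeta}$ over the states with all spins less than $r$. This is the partial trace over the $r$-dimensional quotients of the Verma modules. Up to its normalizing monomial, it is the ADO invariant \cite{ADO} of $L$ opened along $L_1$.

\subsection{Weights on a Heegaard diagram}
A \emph{Heegaard diagram} $\HH$ of $L$ is a $2\ell$-pointed diagram in the sense of \cite{OS}. A surface $\Sigma$ splits $S^3$ into handlebodies $U_\alpha$ and $U_\beta$, and $L_i$ enters $U_\alpha$ at a point $z_i$ and leaves it at a point $w_i$. Curves $\alpha_1,\dots,\alpha_d\subset\Sigma$ bound disjoint disks that cut $U_\alpha$ into $\ell$ balls, each containing one unknotted arc of $L$. The same holds for $\beta_1,\dots,\beta_d$ and $U_\beta$. We orient $\Sigma$ as $\partial U_\beta$.

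A \emph{region} is a component of $\Sigma\setminus(\alpha\cup\beta)$, and a \emph{domain} $D$ is an integer combination of regions. The Euler measure $e(D)\in\frac12\Z$ is the linear extension of $e(R)=\chi(R)-\frac14\#\{\text{corners of }R\}$; it is additive under cutting. Call a quadrant at $p\in\alpha\cap\beta$ \emph{positive} if it is swept out by turning counterclockwise from $\alpha$ to $\beta$, and \emph{negative} otherwise. Let $D^\pm(p)$ be the sum of the multiplicities of $D$ in the two quadrants of sign $\pm$. Let $z_i(D)$ and $w_i(D)$ be the multiplicities at the basepoints. For $n\in\Z^{\alpha\cap\beta}$, put
\begin{gather*}
(\delta D)_p=D^+(p)-D^-(p),\qquad \langle n,D\rangle=\frac14\sum_pn_p\big(D^+(p)+D^-(p)\big),\\
x^D=\prod_ix_i^{z_i(D)-w_i(D)},\qquad \kappa(D)=\sum_i\big(z_i(D)+w_i(D)\big)-e(D).
\end{gather*}
The cycle $\partial D$ passes $(\delta D)_p$ times from $\beta$ to $\alpha$ at $p$, and its class in $H_1(X)$ is $x^D$.

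A \emph{labeling of level $N$} is an element of $\Z^{\alpha\cap\beta}$ whose sum along each of the $2d$ curves is $N$. Since $H_1(S^3)=0$, the labelings of level $0$ are exactly the vectors $\delta D$. Since $H_2(S^3)=0$, the kernel of $\delta$ is spanned by the components of $\Sigma\setminus\alpha$ and of $\Sigma\setminus\beta$. For a labeling $m$ and $n=m+\delta D$, define
\begin{equation}\label{eq:E}
\begin{aligned}
E(m,D)&=\kappa(D)+\frac12\sum_p(m_p+n_p)D^+(p)\\
&=\kappa(D)+\langle m+n,D\rangle+\frac14\sum_p(n_p^2-m_p^2).
\end{aligned}
\end{equation}
Part (1) of the next lemma is the analogue of the additivity of Lipshitz's formula; compare \cite{Sar}.

\begin{lem}\label{lem:E}
\begin{enumerate}
\item $E(m,D+D')=E(m,D)+E(m+\delta D,D')$.
\item $E(m,D)\in\Z$.
\item If $\delta D=0$ and $m$ has level $N$, then $x^D=1$, $e(D)\in\Z$ and $E(m,D)\in(N+1)\Z$.
\end{enumerate}
\end{lem}
\begin{proof}
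Part (1) is equivalent to $\sum_p\big(D^+(p)D'^-(p)-D^-(p)D'^+(p)\big)=0$. A positive and a negative quadrant at $p$ share exactly one half-edge of the graph $\alpha\cup\beta$, so this is a sum over half-edges. At the two ends of an edge the positive quadrants lie on opposite sides, so the two contributions cancel.

By (1), it suffices to prove (2) for a region $R$. Half of its corners are positive, so $e(R)=\chi(R)-\frac12\sum_pR^+(p)$. Hence
\[
E(m,R)\equiv\sum_p\Big(\tbinom{R^+(p)+1}{2}-\tfrac12R^+(p)R^-(p)\Big)\pmod \Z .
\]
The sum $\sum_pR^+(p)R^-(p)$ counts the half-edges with $R$ on both sides, so it is even.

For (3), let $D$ be a component of $\Sigma\setminus\alpha$ or $\Sigma\setminus\beta$. It is a planar surface, say with $k$ boundary circles, and it contains one pair $z_i,w_i$. So $e(D)=2-k$, $\kappa(D)=k$ and $\langle 2m,D\rangle=kN$.
\end{proof}

Suppose that $m,n$ have level $N$ and that $q^{N+1}=1$. By the lemma,
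\[
\omega(m,n):=(-1)^{2e(D)}q^{E(m,D)}x^D,\qquad\delta D=n-m,
\]
does not depend on $D$, and $\omega(m,n)\,\omega(n,n')=\omega(m,n')$. We will use both $N=r-1$ with $q=\zeta$, and $N=-1$ with $q$ generic.

\subsection{Inverted state sum and fibered links}
A \emph{generator} $\g$ is a non-negative labeling of level $1$, that is, a set of $d$ intersection points with one on each curve. Let $G_\g$ be the graph whose vertices are the points of $\g$ and whose edges are the other points $p$. The edge $p$ runs from the vertex on its $\beta$-curve to the vertex on its $\alpha$-curve. A circulation $\nu$ determines a labeling $n$ of level $-1$, by $n_p=\nu_p$ on edges and $n_v=-1-\nu(v)$ on vertices. Thus the labels on $\g$ are the inverted ones.

\begin{defn}
The \emph{inverted state sum} and the \emph{finite state sum} of $(\HH,\g)$ are
\begin{align*}
\Zinv(\HH,\g)&=\sum_{\nu}\omega(-\g,n)\,\frac{\prod_{v\in\g}(q^{-1};q^{-1})_{\nu(v)}}{\prod_{p\notin\g}(q)_{\nu_p}},\\
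Z_\zeta(\HH,\g)&=\sum_{n\geq0\text{ of level }r-1}\omega\big((r-1)\g,n\big)\,\frac{(q)_{r-1}^{\,d}}{\prod_p(q)_{n_p}}\bigg\vert_{q=\zeta}.
\end{align*}
We call $(\HH,\g)$ \emph{$\eta$-convergent} if $\omega(-\g,n)$ has positive $\eta$-degree for every $\nu\neq0$.
\end{defn}

Recall that $(q^{-1};q^{-1})_k=(-1)^kq^{-\binom{k+1}2}(q)_k$. By the second line of \eqref{eq:E}, the $\nu$-th term of $\Zinv$ is therefore
\begin{equation}\label{eq:sym}
(-1)^{2e(D)+|\nu|}\;q^{\kappa(D)+\langle\delta D-2\g,\,D\rangle}\;x^D\;\frac{\prod_v[\nu(v)]!}{\prod_p[\nu_p]!},\qquad\delta D=n+\g .
\end{equation}

\begin{lem}\label{lem:factor}
$Z_\zeta(\HH,\g)$ is the sum of the terms of $\Zinv(\HH,\g)$ with all $\nu(v)<r$, evaluated at $q=\zeta$. If $(\HH,\g)$ is $\eta$-convergent, then $\Zinv(\HH,\g)\in\Z[q^{\pm1}]((x))_\eta$, and
\[
\Zinv(\HH,\g)\big\vert_{q=1}=\frac1{\nabla_\g(x)},\qquad
\Zinv(\HH,\g)\big\vert_{q=\zeta}=\frac{Z_\zeta(\HH,\g)}{\nabla_\g(x^r)},
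\]
where $\nabla_\g\in\Z[x^{\pm1}]$ is $1$ plus terms of positive $\eta$-degree.
\end{lem}
\begin{proof}
The map $n\mapsto n+r\g$ matches the terms in the first claim. Indeed $E((r-1)\g,D)\equiv E(-\g,D)$ modulo $r$ by the first line of \eqref{eq:E}, and $(\zeta)_{r-1}/(\zeta)_{r-1-k}=(\zeta^{-1};\zeta^{-1})_k$.

Circulations form a finitely generated monoid, so $\eta$-convergence leaves finitely many terms in each degree. Apply Lemma \ref{lem:circ} to $G_\g$ with the exponent $E(-\g,D)-\sum_v\binom{\nu(v)+1}2$. The quadratic part of $E(-\g,D)$ is $\frac12\sum_p(\delta D)_pD^+(p)$, which is congruent to $e(D)$ modulo $\Z$ by Lemma \ref{lem:E}(2). So $\sigma(\nu)=(-1)^{2e(D)+|\nu|}$, and $\Zinv$ is obtained from $\Theta$ by the substitution $t^\nu\mapsto\sigma(\nu)x^D$. Let $\nabla_\g$ be the image of $\det(I-T)$. The substitution sends $\sigma(\nu)^{r-1}t^{r\nu}$ to $\sigma(\nu)x^{rD}$, and both formulas follow.
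\end{proof}

We can now state the main result.

\begin{thm}\label{thm:main}
Let $\eta\in H^1(X;\Z)$ be a primitive class represented by a fibration $X\to S^1$, with $\eta(\mu_i)\neq0$ for all $i$. For instance, $L$ can be any fibered link and $\eta$ the total degree. Then $\nabla$ is invertible in $\Z((x))_\eta$, and there is a unique series
\[
S_\eta(x,q)\in\Z[q^{\pm1}]((x))_\eta
\]
such that the $h$-expansion of $W_0S_\eta$ is $\MMR_L$. Put $F_L=(x_1^{\frac12}-x_1^{-\frac12})W_0S_\eta$. Then the following hold.
\begin{enumerate}
\item $F_L\doteq\prod_{i=1}^\ell(1-x_i)\cdot\Zinv(\HH,\g)$ for every $\eta$-convergent pair $(\HH,\g)$, and such a pair exists. In particular, the part of $F_L$ of lowest $\eta$-degree is, up to sign, a single monomial in $q$ and $x$.
\item $S_\eta(x,\zeta)=N_\zeta(x)/\nabla(x^r)$ for every root of unity $\zeta$ of order $r\geq2$.
\item If $L$ is a knot, then $F_L$ is annihilated by the quantum $A$-polynomial, that is, by the recursion operator of the unreduced colored Jones polynomials.
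\end{enumerate}
In particular, \cite[Conjecture 1]{P21} is true.
\end{thm}

The proof uses three propositions, which are proved in the next three subsections.

\begin{prop}\label{prop:inv}
Let $(\HH,\g)$ and $(\HH',\g')$ be Heegaard diagrams of $L$ with generators, and suppose that $Z_{-1}(\HH,\g)\neq0$. Then there are $k\in\Z$ and $A\in\Z^\ell$, independent of $\zeta$ and $r$, such that $Z_\zeta(\HH,\g)=\zeta^kx^{(r-1)A}Z_\zeta(\HH',\g')$.
\end{prop}

\begin{prop}\label{prop:braid}
There is a pair $(\HH',\g')$ such that $\displaystyle Z_\zeta(\HH',\g')=N_\zeta(x)\prod_{i=2}^\ell\frac{1-x_i^{-r}}{1-x_i^{-1}}$ for all $\zeta$.
\end{prop}

\begin{prop}\label{prop:fib}
For $\eta$ as in Theorem \ref{thm:main}, there is an $\eta$-convergent pair $(\HH,\g)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(\HH,\g)$ be any $\eta$-convergent pair. Then $Z_{-1}(\HH,\g)$ has constant term $1$, so Propositions \ref{prop:inv} and \ref{prop:braid} give
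\begin{equation}\label{eq:compare}
Z_\zeta(\HH,\g)=\zeta^k\,\frac{\theta(x^r)}{\theta(x)}\,N_\zeta(x),\qquad\theta(x)=x^A\prod_{i=2}^\ell(1-x_i^{-1}),
\end{equation}
with $k$ and $A$ independent of $\zeta$.

We first compare the determinants. Let $r$ be prime and reduce modulo $\zeta-1$, so that $\Z[\zeta]$ becomes $\mathbb F_r$. Lemmas \ref{lem:circ} and \ref{lem:factor} give $N_\zeta\equiv\nabla^{r-1}$ and $Z_\zeta(\HH,\g)\equiv\nabla_\g^{r-1}$; for $r=2$ the signs in Lemma \ref{lem:circ} do not matter. By \eqref{eq:compare}, $(\theta\nabla)^{r-1}=\nabla_\g^{r-1}$ in $\mathbb F_r[x^{\pm1}]$. So modulo $r$, the polynomial $\theta\nabla$ is a non-zero scalar multiple of $\nabla_\g$. The scalar is the residue of the constant term $c_0$ of $\theta\nabla$. Since this holds for every prime,
\[
\theta\nabla=c_0\nabla_\g,\qquad c_0=\pm1 .
\]
In particular $\nabla$ is invertible in $\Z((x))_\eta$. Define
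\[
S_\eta=c_0\,q^{-k}\,\theta(x)\,\Zinv(\HH,\g).
\]
This series satisfies (1), and it satisfies (2) by \eqref{eq:compare} and Lemma \ref{lem:factor}.

Next we compute its $h$-expansion $S_\eta=\sum_jS_jh^j$. Fix $j$ and take an odd prime $r\geq j+2$. The $r$-th cyclotomic polynomial is congruent to $h^{r-1}$ modulo $r$, so there is a ring map $\Z[\zeta]\to\mathbb F_r[h]/(h^{r-1})$ with $\zeta\mapsto1+h$. Let $N_j(x,\tau)$ be the coefficient of $h^j$ in the image of $N_\zeta$, with the factors $\tau^{|\nu|}$ inserted. Lemma \ref{lem:circ}(2), applied to the $R$-matrix state sum, gives
\[
P_j(x,\tau)\,\nabla(x^r,\tau^r)\equiv N_j(x,\tau)\,\nabla(x,\tau)^{2j+1}\pmod r .
\]
Both sides are polynomials in $\tau$, so we may put $\tau=1$. On the other hand, (2) gives $S_j\nabla(x^r)\equiv N_j(x,1)$. As $\nabla(x^r)$ is invertible, we get
\[
S_j\,\nabla(x)^{2j+1}\equiv P_j(x,1)\pmod r .
\]
Both sides have integer coefficients and do not depend on $r$, so they are equal. Thus $W_0S_\eta$ expands to $\MMR_L$. Uniqueness holds because a Laurent polynomial in $q$ is determined by its Taylor series at $q=1$.

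Part (3) follows as in \cite{P21}. Apply the recursion operator to $(x^{\frac12}-x^{-\frac12})\MMR_L$. The result vanishes at $x=q^n$ for all $n\geq1$, so it is zero. Hence, when the operator is applied to $F_L$, each coefficient is a Laurent polynomial in $q^{\frac12}$ with zero Taylor series.
\end{proof}

\begin{rmk}
The cone over a fibered face is open, so it contains classes $\eta$ as in the theorem. The series $(x_1^{\frac12}-x_1^{-\frac12})\MMR_L$ is a link invariant whose denominators are powers of $\Delta_L$ \cite{R99}. The $\eta$-lowest monomial of $\Delta_L$ is constant on a fibered cone \cite{McM}. So $F_L$ depends only on $L$ and the face. By uniqueness, it agrees with the series of \cite{P21,PS} for that monomial whenever the latter is defined.
\end{rmk}

\begin{rmk}
Part (2) is the relation conjectured in \cite{GHNPPS}. That the leading coefficient is a monomial was shown in \cite{OSSS} for homogeneous braid knots and for fibered knots up to 12 crossings. Its counterpart for the ADO invariants of fibered links is due to L\'opez Neumann and van der Veen \cite{LNV}.
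\end{rmk}

\begin{eg}[Trefoil]
The genus one diagram of a trefoil has three points $p_0,p_1,p_2$. A bigon $B_z\ni z$ joins $p_0$ to $p_1$, and a bigon $B_w\ni w$ joins $p_2$ to $p_1$. Take the handedness for which both corners at $p_1$ are positive, and let $\g=p_0$. The circulation $(\nu_{p_1},\nu_{p_2})=(i,j)$ has $D=(i+j)B_z-jB_w$ and $E(-\g,D)=\binom{i+1}2$. Hence
\begin{align*}
(1-x)\Zinv&=(1-x)\sum_{i,j\geq0}(-1)^jq^{-ij-\binom{j+1}2}\qbin{i+j}{j}_qx^{i+2j}\\
&=1-q^{-1}x^2-q^{-2}x^3+q^{-5}x^5+\cdots .
\end{align*}
Up to a monomial, this is the series of the left-handed trefoil in \cite{GM}.
\end{eg}

\subsection{Heegaard moves}
We begin with a local identity. Let $B$ be a bigon region with positive corner $p$ and negative corner $p'$, containing $\iota$ basepoints, and put $y=q^\iota x^B$. Let $n^{(j)}$, for $0\leq j\leq k$, be labelings that take the values $j$ and $k-j$ at $p$ and $p'$ and agree elsewhere. By \eqref{eq:E}, $\omega(n^{(0)},n^{(j)})=(-y)^jq^{\binom j2}$. The $q$-binomial theorem gives
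\begin{equation}\label{eq:bigon}
\sum_j\omega(n^{(0)},n^{(j)})\qbin kj_q=(y;q)_k,\qquad
\sum_j\omega(n^{(k)},n^{(j)})\qbin kj_q=(y^{-1};q^{-1})_k .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:inv}]
Throughout, $q=\zeta$ and $N=r-1$.

\emph{Change of generator.} On a fixed diagram, $Z_\zeta(\HH,\g)=\omega(N\g,N\g')Z_\zeta(\HH,\g')$. Choose $D$ with $\delta D=\g'-\g$. Then
\[
E(N\g,ND)=N^2E(\g,D)-\tbinom N2\,2\kappa(D).
\]
We have $\zeta^{\binom N2}=(-1)^N\zeta$ and $2\kappa(D)\equiv2e(D)$ modulo $2$. Therefore $\omega(N\g,N\g')=\zeta^{E(\g,D)-2\kappa(D)}(x^D)^{r-1}$, which has the required form.

Any two diagrams of $L$ are related by isotopies, handleslides, stabilizations and their inverses, all away from the basepoints \cite[Section 3]{OS}. An isotopy is a sequence of finger moves and their inverses. After finger moves, a handleslide can be performed along an arc lying in a single region. So we consider three moves $\HH\to\HH'$, each of which only adds intersection points. A labeling of $\HH$ extends to $\HH'$: we label the new points by $0$, or by the level in the case of a stabilization. This preserves generators, as well as the factor $(q)_N^d/\prod_p(q)_{n_p}$. We check two things for each move:
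\begin{enumerate}
\item[(a)] extension preserves $\omega(m,n)$;
\item[(b)] the terms of $Z_\zeta(\HH',\cdot)$ that are not extensions sum to zero.
\end{enumerate}
This is enough. By (b) with $r=2$, if $Z_{-1}$ is non-zero on $\HH'$, then $\HH$ has a generator. So every diagram along the way has generators, and before each move we can pass to a generator of the smaller diagram.

\emph{Stabilization.} Here (b) is vacuous. Extend $D$ over the new handle with the multiplicity $t$ of the surrounding region. Then $e(D)$ decreases by $2t$, and $\langle m+n,D\rangle$ increases by $2Nt$. So $E$ changes by $2rt$, which proves (a).

\emph{Finger move.} Suppose the finger crosses the region $R$, and let $R_1,R_2$ be the regions beyond the two curves. Give the new bigon the multiplicity $D(R_1)+D(R_2)-D(R)$, so that $\delta D$ vanishes at the new points. The move adds $\frac12$ to $e(R)$, subtracts $\frac12$ from each of $e(R_1)$ and $e(R_2)$, and creates a bigon of measure $\frac12$. So $e(D)$ is unchanged, which proves (a). Claim (b) is \eqref{eq:bigon} with $y=1$.

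\emph{Handleslide.} We slide $\alpha_1$ over $\alpha_2$; the argument for $\beta$-curves is the same. Let $R$ be the region containing the arc of the slide, and let $R_1$ be the region across $\alpha_1$ from it. Put $t=D(R_1)-D(R)$. Extend $D$ by adding $t$ on the band and on the thin annulus between $\alpha_2$ and the new curve $\alpha_1'$. The move cuts $R$ along an arc, gives $R_1$ four more corners, and otherwise creates only rectangles. (If $\alpha_2$ meets no $\beta$-curve, it lowers $\chi(R_1)$ by $1$ instead of adding corners.) So $e(D)$ decreases by $t$. The average multiplicity at each point of $\alpha_2$ increases by $t/2$, so $\langle m+n,D\rangle$ increases by $Nt$. Thus $E$ changes by $rt$, which proves (a).

For (b), let $p_1,p_2,\dots$ be the points of $\alpha_2$ in order, starting from the band, and let $p_i'$ be their copies on $\alpha_1'$. Choose the direction so that the thin rectangle $p_ip_{i+1}p'_{i+1}p'_i$ has its positive corners at $p_i$ and $p'_{i+1}$. Fix the sums $M_i=n_{p_i}+n_{p'_i}$ and all other labels, and let $j_i=n_{p_i'}$ vary. Then $k=\sum j_i$ is fixed, $k$ and all $M_i$ are less than $r$, and $\sum M_i=r-1+k$. Adding the $i$-th rectangle moves one unit from $j_i$ to $j_{i+1}$. By \eqref{eq:E}, it multiplies $\omega$ by $q^{M_i-j_i+j_{i+1}+1}$. This exponent is also the change in $\sum_{i<i'}(M_i-j_i)j_{i'}$. So the sum over the $j_i$ is a multiple of
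\[
\sum_{\sum j_i=k}q^{\sum_{i<i'}(M_i-j_i)j_{i'}}\prod_i\qbin{M_i}{j_i}_q=\qbin{r-1+k}{k}_q,
\]
by the $q$-Vandermonde identity. At $q=\zeta$ this vanishes for $0<k<r$.
\end{proof}

\subsection{The diagram of a braid}
\begin{proof}[Proof of Proposition \ref{prop:braid}]
\emph{The diagram.} Draw the braid on $S^2$ and close all strands to the right. Mark a point on each component, using the place where $L_1$ was opened as its marked point. Erase a short arc at each marked point, and a short arc of the over-strand at each crossing. Surround each remaining arc by a thin oval; these are the $\beta$-curves. At each crossing, join the ends of the erased arc by a tube above $S^2$. Its $\alpha$-curve runs along the erased arc and back along the underside of the tube. At the $i$-th marked point, let the erased arc run from $z_i$ to $w_i$, and surround it by a small $\alpha$-circle. Finally, delete the circle and the oval that surround $z_1$. The result is a Heegaard diagram $\HH'$ of $L$, with $U_\alpha$ above.

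The $\alpha$-curve of a crossing meets, in order, the oval of the incoming over-strand, the oval of the under-strand twice, and the oval of the outgoing over-strand. Given a state, we label these four points at level $N$ by
\[
N-o,\quad a,\quad b,\quad o' .
\]
At a marked point of spin $s$, the circle meets the incoming and the outgoing oval once on each side of the strand. We label the two points on the left by $N-s$ and $s$, and the two on the right by $0$. The level conditions then say exactly that $o=a+b+o'$ and $s'=s+a+b$. Spins do not decrease along an oval, so they vanish along the deleted one. Let $\g'$ be the generator given by the zero state and $N=1$.

Every non-negative labeling of level $r-1$ comes from a unique state with spins less than $r$, by moving units from left to right across the bigons containing $z_i$ and $w_i$, for $i\geq2$. The left corner of the $z_i$-bigon is positive, and that of the $w_i$-bigon is negative. By \eqref{eq:bigon}, summing over these moves gives the factor
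\[
(\zeta^{-1}x_i^{-1};\zeta^{-1})_{r-1-s}\,(\zeta x_i^{-1};\zeta)_s=\frac{1-x_i^{-r}}{1-x_i^{-1}} .
\]
By Lemma \ref{lem:factor}, it remains to show that \eqref{eq:sym} equals \eqref{eq:W} for the labeling of level $-1$ given by a state.

\emph{The domain.} Give the faces of the link diagram multiplicities $f$, with $f=0$ on the outer face, so that $f$ increases by the spin when we cross a segment from its left to its right. The inner face then has $f=\mathsf n$. The inside of an oval is cut at the crossings into pieces, one per segment. Give them multiplicities $u$ that change by $-\epsilon c$ at each undercrossing and agree at the two ends of each tube. This is possible because each component is cut at its marked point. Inside a circle, use the adjacent $u$ on the two bigons, and the $f$ of the right-hand face between them.

The resulting domain $D$ has $\delta D=(-o,a,b,o')$ at a crossing, and $\delta D=(-s,s)$ at the left points of a circle, as required. Also $x^D=\prod y^{-\epsilon c}$. We normalize $u=0$ at $z_1$. Then $D$ does not jump across the two deleted curves, and it vanishes near $z_1$. So we can compute as if these curves were present.

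\emph{The exponent.} The vector $\delta D-2\g'$ is $(-2-o,a,b,o')$ at a crossing and $(-2-s,s)$ at the left points of a circle. The exponent $\kappa(D)+\langle\delta D-2\g',D\rangle$ splits into terms containing $f$ and terms containing $u$.

At a crossing, let $\bar f$ and $\bar f'$ be the means of $f$ on the two sides of the incoming and of the outgoing over-strand. Then $\bar f'-\bar f=\epsilon(s+s')/2$. The four points contribute $\frac12\big((-2-c)\bar f+c\bar f'\big)$. Each of the four faces has two corners here, and these contribute $\bar f+\bar f'$ to $-e(D)$. The total is $\bar f'+\epsilon c(s+s')/4$. At a marked point the corresponding total is $-\bar f+\bar f=0$.

There remains the term $-\sum\chi(\text{face})f$. The faces with $\chi\neq0$ are disks: the outer face, the inner face, and one face directly above each crossing. The last of these has $f=\bar f'-\epsilon o'/2$. So the terms containing $f$ add up to
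\begin{equation}\label{eq:fterms}
-\mathsf n+\sum_{\text{crossings}}\epsilon\Big(\frac{c(s+s')}4+\frac{o'}2\Big).
\end{equation}

Now take an oval whose pieces have multiplicities $u_0,\dots,u_t$ and spins $s_0,\dots,s_t$. Cut each tube along its waist. Each end of the oval is then a bigon with a disk removed or a bigon with a basepoint, and in both cases it contributes half its multiplicity to $\kappa(D)$. The rest of the oval consists of rectangles. So the oval contributes
\[
\frac{u_0+u_t}2+\frac12\Big(s_0u_0+\sum_{j=1}^t(s_j-s_{j-1})\frac{u_{j-1}+u_j}2-(2+s_t)u_t\Big).
\]
Summing by parts, this equals
\begin{equation}\label{eq:uterms}
-\sum_{j=1}^t(u_j-u_{j-1})\Big(\frac12+\frac{s_{j-1}+s_j}4\Big)=\sum\epsilon\Big(\frac c2+\frac{c(s+s')}4\Big),
\end{equation}
where the last sum is over the undercrossings of the oval. Together, \eqref{eq:fterms} and \eqref{eq:uterms} give the exponent of $q$ in \eqref{eq:W}.

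\emph{The sign.} Work modulo $2$. A crossing contributes $o$ to $|\nu|$. It contributes $o+o'$ to $2e(D)$ through the face corners, and $c$ through the ends of the oval beneath it. The total is $o'+c\equiv b$. A marked point contributes $s+s\equiv0$. Finally, the factorials in \eqref{eq:sym} and \eqref{eq:W} are the same.
\end{proof}

\subsection{The diagram of a fibration}\label{subsec:fib}
The following is a variant of the usual Heegaard diagram of an open book; compare \cite{HKM}.

\begin{proof}[Proof of Proposition \ref{prop:fib}]
Write $X=F\times[0,1]/(y,1)\sim(\phi(y),0)$, and let $F_t=F\times\{t\}$. Since $\eta(\mu_i)\neq0$, we can arrange that the orbits of $\partial_t$ on $\partial X$ are meridians. Cut the tubular neighborhood of each $L_i$ along two meridian disks into balls $B_i^-$ and $B_i^+$. This divides $\partial F$ into alternating intervals, whose unions we call $\partial_-$ and $\partial_+$. Put
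\[
U_\alpha=F\times[0,\tfrac12]\cup\bigcup_iB_i^-,\qquad U_\beta=F\times[\tfrac12,1]\cup\bigcup_iB_i^+ .
\]

The surface $F$ is connected, so it is obtained from a collar of $\partial_-$ by attaching $1$-handles. Let $\sfb_1,\dots,\sfb_d$ be their cores, extended to end on $\partial_-$. Let $\sa_1,\dots,\sa_d$ be their cocores, which end on $\partial_+$. The $\sa_i$ cut $F$ into a collar of $\partial_-$, and the $\sfb_i$ cut it into a collar of $\partial_+$. So the disks $\sa_i\times[0,\frac12]$ and $\sfb_i\times[\frac12,1]$ cut $U_\alpha$ and $U_\beta$ into $\ell$ balls each, and their boundaries form a Heegaard diagram of $L$. On $F_{1/2}$ the intersection points are the $g_i=\sa_i\cap\sfb_i$, and they form a generator $\g$. The remaining points are those of $\sa_i\cap\phi(\sfb_j)$ on $F_0$, which we take to be transverse.

Embed $G_\g$ in the union of the disks, so that the edge $p\in\sa_i\cap\phi(\sfb_j)$ runs from $g_j$ to $p$ in the $\beta$-disk, and then to $g_i$ in the $\alpha$-disk. Each edge goes once around the base circle. If $D$ is the domain of a circulation $\nu$, then $\partial D$ is homologous to the cycle $\nu$ within the disks. Hence $x^D$ has $\eta$-degree $|\nu|$.
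\end{proof}

\section{Connection to flow loops}\label{sec:flow}
Let $L$ be a fibered link. We recall the count defined in \cite[Section 2]{P26}. Take a flow on $S^3\setminus L$ that is transverse to the pages, has $L$ as a sink, and has non-degenerate periodic orbits. A \emph{multi-loop} $\Gamma$ is a finite set of primitive periodic orbits with multiplicities. Elliptic orbits, which include sinks and sources, may only have multiplicity one. A hyperbolic orbit of multiplicity $k$ is drawn as $k$ parallel strands in the band spanned by its unstable direction, as on a knot holder. Let $\xi$ be a generic vector field tangent to the pages that points towards $L$ near $L$. Let $\ell_\xi$ be its zero locus, oriented by the flow and weighted by the index. Then
\[
\Phi_L=\sum_\Gamma(-1)^{\mathrm{el}(\Gamma)+\mathrm{nh}(\Gamma)}\,q^{\lk(\Gamma,\Gamma^\xi)-\lk(\Gamma,\ell_\xi)}\,x^{[\Gamma]} .
\]
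Here $\Gamma^\xi$ is the push-off along $\xi$, and $\mathrm{el}$ and $\mathrm{nh}$ count the elliptic and the negative hyperbolic orbits with multiplicity. By \cite[Theorem A and the remark following it]{P26}, $\Phi_L$ does not depend on the flow or on $\xi$.

\begin{thm}\label{thm:flow}
For every fibered link, $\Phi_L\doteq F_L$.
\end{thm}
\begin{proof}
We show that $\Phi_L=\prod_i(1-x_i)\cdot\Zinv(\HH,\g)$ for the diagram of Section \ref{subsec:fib}. Choose a metric on the fibers in which the arcs $\sa_i$, $\sfb_j$, $\phi(\sfb_j)$ and $\partial F$ meet at right angles wherever they meet in the diagram. Let $\lambda$ be the line field, tangent to the pages, that is parallel to $\sfb_j$ along the $\beta$-disks and perpendicular to $\sa_i$ along the $\alpha$-disks.

\emph{Step 1: the flow.} A page is $F$ together with an outer collar, on which $\phi$ is the identity. Take a gradient vector field on the page that points towards $L$ near $L$. We choose it to have a saddle at each $g_i$, with stable arc $\sa_i$ and unstable arc $\sfb_i$, and one source in the collar beside each interval of $\partial_+$. Let $\psi$ be its flow for a long time. Run this flow once on each of $[0,\frac12]$ and $[\frac12,1]$, so that the return map is $\psi\phi\psi$. This is the standard construction of a Smale diffeomorphism \cite{SS}. Its periodic points are the $\ell$ sources and those of a hyperbolic set coded by the paths in $G_\g$.

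Take $\xi$ radial on the collar. The orbit of the $i$-th source is a $0$-framed meridian of $L_i$, and it links neither $\ell_\xi$ nor any other orbit. So it contributes the factor $1-x_i$. By \cite{BW}, collapsing the stable direction isotopes the other orbits onto a knot holder. This knot holder is $G_\g$ thickened slightly in the direction $\lambda$, with a branch line at each $g_i$.

A multi-loop $\Gamma$ on the knot holder determines a circulation $\nu$, and at each branch line a shuffle of the incoming bunches of strands. Every choice of $\nu$ and of shuffles arises exactly once. Indeed, such a choice determines a link on the knot holder. Strands with different forward itineraries are ordered like the corresponding periodic points, and strands with the same itinerary stay parallel forever. Now fix $\nu$ and its domain $D$. We show that these multi-loops sum to \eqref{eq:sym}. Their class is $x^D$. Let $C$ be the $2$-chain with $\partial C=\nu$ that is the sum of $D$ and a chain in the $\alpha$- and $\beta$-disks.

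\emph{Step 2: linking numbers.} For a cycle $\gamma$ near $G_\g$, let $\gamma^\sharp$ be the average of its four push-offs within the pages, in the directions at $45^\circ$ to $\lambda$. If we push by a very small distance, then $\lk(\Gamma,\Gamma^\sharp)$ is the self-linking number $\lk(\Gamma,\Gamma^\lambda)\in\frac12\Z$. If the distance is large compared with the width of the knot holder, it is $\lk(\nu,\nu^\sharp)$. The cycle $\nu^\sharp$ misses the disks, and it crosses $\Sigma$ with weight $\frac14(\delta D)_p$ in each quadrant at $p$. So
\[
\lk(\nu,\nu^\sharp)=C\cdot\nu^\sharp=\langle\delta D,D\rangle .
\]

As the distance grows, $\Gamma^\sharp$ passes through $\Gamma$ wherever two nearby strands on a page differ by a vector at $45^\circ$ to $\lambda$. Strands in one strip or in one $\beta$-disk differ in the direction $\lambda$, so they do not contribute. For two strands that reach a branch line along different strips, the difference vector makes a quarter turn from $\lambda^\perp$ to $\lambda$. This gives two crossings of the same sign, each of weight $\frac14$. The sign depends on whether the order of the strands along $\sfb_i$ agrees with the order of their strips along $\sa_i$. So every such pair contributes $q^{\pm\frac12}$, and the sum over the shuffles at a branch line is the symmetric $q$-multinomial coefficient. Thus
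\[
\sum_\Gamma q^{\lk(\Gamma,\Gamma^\lambda)}=q^{\langle\delta D,D\rangle}\frac{\prod_v[\nu(v)]!}{\prod_p[\nu_p]!}.
\]

\emph{Step 3: the framing.} Let $\rho$ be the Euler number of the tangent planes of the pages over $C\cap X$, relative to $\lambda$ along $\nu$ and to the outward normal on $\partial X$. Relative to $\xi$, this Euler number would be $\lk(\Gamma,\ell_\xi)$. A change of framing changes the self-linking number and the relative Euler number by the same amount, so
\[
\lk(\Gamma,\Gamma^\xi)-\lk(\Gamma,\ell_\xi)=\lk(\Gamma,\Gamma^\lambda)-\rho .
\]
The unordered pair $\{\lambda,\lambda^\perp\}$ is defined over all the disks. It extends over $\partial X$ as the tangent and normal lines of $\partial F$. So only the parts $D_0$ and $D_{1/2}$ of $D$ on the two fibers contribute to $\rho$, and each region contributes its Euler measure up to sign. The orientation of $\Sigma$ agrees with that of $F_0$ and is opposite to that of $F_{1/2}$. Hence $\rho=e(D_0)-e(D_{1/2})$.

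As $F$ is a Seifert surface, $\Sigma$ is the double of $F$, with the basepoints at $\partial_-\cap\partial_+$. So $e(D)=e(D_0)+e(D_{1/2})$. The arcs $\sa_i$ and $\sfb_i$ cut $F$ into disks swept out by gradient lines. Each of these disks has four corners on $\partial F$, less two for each basepoint on it, and its other corners are at $\g$. Therefore
\[
e(D_{1/2})+\langle\g,D\rangle=\frac12\sum_i\big(z_i(D)+w_i(D)\big).
\]
It follows that $-\rho=\kappa(D)-2\langle\g,D\rangle$, which is the rest of the exponent in \eqref{eq:sym}.

\emph{Step 4: the sign.} Modulo $2$, $\mathrm{nh}(\Gamma)$ is the number of half-turns of $\lambda$ relative to $\xi$ along $\Gamma$. This is congruent to $2\rho\equiv2e(D)+4\langle\g,D\rangle\equiv2e(D)+|\nu|$.
\end{proof}

\section{Beyond fibered links}\label{sec:beyond}
Park asked for the most general class of links to which inverted state sums apply \cite[Section 5]{P21}. For knots and Heegaard diagrams, Proposition \ref{prop:fib} has a converse.

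\begin{prop}
A knot has an $\eta$-convergent pair $(\HH,\g)$, for a generator $\eta$ of $H^1(X;\Z)$, if and only if it is fibered.
\end{prop}
\begin{proof}
Suppose that $(\HH,\g)$ is $\eta$-convergent. Any other generator $\g'$ restricts to a non-zero circulation on $G_\g$, with $\delta D=\g'-\g$. Up to a fixed sign, the $\eta$-degree of $x^D$ is the difference of the Alexander gradings. So $\g$ is the only generator in an extreme Alexander grading, and $\widehat{HFK}$ is $\Z$ in that grading. By \cite{Ghi,Ni}, the knot is fibered.
\end{proof}

\begin{rmk}
The series itself does not detect fiberedness. The pretzel knot $P(3,-7,5,-5,8)$ is fibered, while its mutant $P(3,5,-7,-5,8)$ is not \cite{Gab,LW}. Mutants have the same colored Jones polynomials \cite{MT}. So by Theorem \ref{thm:main}, the MMR expansion of the second knot also re-sums with Laurent polynomial coefficients.
\end{rmk}

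For a general knot, the conjecture of \cite{GM} is often stated with $F_K\in x^{-\frac12}\Z((q))[[x]]$, as in \cite{PS}. When $\Delta_K\neq1$, this form is also part of \cite[Conjecture 2]{P21}. It is false, even if we allow any finite number of negative powers of $x$.

\begin{thm}\label{thm:counter}
Let $K$ be the pretzel knot $P(-3,5,7)$, or its connected sum with a fibered knot. Then the coefficients of the powers of $h$ in $\MMR_K$ have poles of unbounded order at $x=0$. So $\MMR_K$ is not the coefficientwise expansion of any series whose powers of $x$ are bounded below.
\end{thm}
\begin{proof}
Let $K=P(-3,5,7)$, which has $\Delta_K=1$. Suppose the pole orders are at most $C$. Since $P_{K,j}\in\Z[x+x^{-1}]$, equation \eqref{eq:MMRknot} becomes
\[
J_{K,n}(q)=\sum_{|k|\leq C}c_k\,q^{kn},\qquad c_k\in\Z[[h]].
\]
The equations for $n=1,\dots,2C+1$ form a Vandermonde system, so $c_k\in\Q(q)$. Hence the highest and the lowest degree of $J_{K,n}$ are both $O(n)$.

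In the standard pretzel diagram, smooth the columns with $5$ and $7$ crossings vertically, and the remaining column horizontally. This is the all-$A$ or the all-$B$ state. Every crossing joins two different circles, so the state is adequate. It differs from the oriented smoothing at $12$ crossings. The degree formula for semi-adequate diagrams \cite{FKP} then shows that one of the extreme degrees of $J_{K,n}$ is $\pm6n^2+O(n)$, a contradiction.

If $K'$ is fibered, then $\MMR_{K\#K'}=\MMR_K\cdot\MMR_{K'}$, and $\MMR_{K'}$ is a unit of $\Z[[h]]((x))$ by Theorem \ref{thm:main}. So the pole orders are unbounded for $K\#K'$ as well.
\end{proof}

This does not rule out a re-summation that is infinite in both directions in $x$.

\section{Future directions}
The following questions are not settled here.
\begin{itemize}
\item Can the convergent diagram always be taken to come from a braid? In other words, is every fibered knot nice, as conjectured in \cite{OSSS}?
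\item Which non-fibered knots have a re-summation in $\Z((q))((x))$? Can it be obtained from a Heegaard diagram on which $\Zinv$ converges $q$-adically?
\item Does the construction extend to other Lie algebras, with domains taking values in the root lattice?
\item The exponent $E(m,D)$ has the form of a Maslov index. Is $F_L$ the Euler characteristic of a homology theory built from the same diagram?
\end{itemize}

\begin{thebibliography}{GHNPPS}
\bibitem[ADO]{ADO} Y. Akutsu, T. Deguchi and T. Ohtsuki, \emph{Invariants of colored links}, J. Knot Theory Ramifications 1 (1992).
\bibitem[BNG]{BNG} D. Bar-Natan and S. Garoufalidis, \emph{On the Melvin-Morton-Rozansky conjecture}, Invent. Math. 125 (1996).
\bibitem[BW]{BW} J. Birman and R. Williams, \emph{Knotted periodic orbits in dynamical systems II: knot holders for fibered knots}, Contemp. Math. 20 (1983).
\bibitem[FKP]{FKP} D. Futer, E. Kalfagianni and J. Purcell, \emph{Slopes and colored Jones polynomials of adequate knots}, Proc. Amer. Math. Soc. 139 (2011).
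\bibitem[Gab]{Gab} D. Gabai, \emph{Detecting fibred links in $S^3$}, Comment. Math. Helv. 61 (1986).
\bibitem[Ghi]{Ghi} P. Ghiggini, \emph{Knot Floer homology detects genus-one fibred knots}, Amer. J. Math. 130 (2008).
\bibitem[GHNPPS]{GHNPPS} S. Gukov, P.-S. Hsin, H. Nakajima, S. Park, D. Pei and N. Sopenko, \emph{Rozansky-Witten geometry of Coulomb branches and logarithmic knot invariants}, J. Geom. Phys. 168 (2021).
\bibitem[GM]{GM} S. Gukov and C. Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021).
\bibitem[GPPV]{GPPV} S. Gukov, D. Pei, P. Putrov and C. Vafa, \emph{BPS spectra and 3-manifold invariants}, J. Knot Theory Ramifications 29 (2020).
\bibitem[HKM]{HKM} K. Honda, W. Kazez and G. Mati\'c, \emph{On the contact class in Heegaard Floer homology}, J. Differential Geom. 83 (2009).
\bibitem[Kup]{Kup} G. Kuperberg, \emph{Noninvolutory Hopf algebras and 3-manifold invariants}, Duke Math. J. 84 (1996).
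\bibitem[LW]{LW} A. Lecuona and A. Wand, \emph{Fibered ribbon pretzels}, arXiv:2408.03644.
\bibitem[Lip]{Lip} R. Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. 10 (2006).
\bibitem[LN]{LN} D. L\'opez Neumann, \emph{Kuperberg invariants for balanced sutured 3-manifolds}, arXiv:1904.05786.
\bibitem[LNV]{LNV} D. L\'opez Neumann and R. van der Veen, \emph{Non-semisimple $\mathfrak{sl}_2$ quantum invariants of fibred links}, arXiv:2407.15561.
\bibitem[MW]{MW} J. Martel and S. Willetts, \emph{Unified invariant of knots from homological braid action on Verma modules}, arXiv:2112.15204.
\bibitem[McM]{McM} C. McMullen, \emph{The Alexander polynomial of a 3-manifold and the Thurston norm on cohomology}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).
\bibitem[MM]{MM} P. Melvin and H. Morton, \emph{The coloured Jones function}, Comm. Math. Phys. 169 (1995).
\bibitem[MT]{MT} H. Morton and P. Traczyk, \emph{The Jones polynomial of satellite links around mutants}, Contemp. Math. 78 (1988).
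\bibitem[Ni]{Ni} Y. Ni, \emph{Knot Floer homology detects fibred knots}, Invent. Math. 170 (2007).
\bibitem[OSSS]{OSSS} P. Orland, L. San Mart\'in Su\'arez, T. Saunders-A'Court and J. Svoboda, \emph{Quantum invariants and fiberedness}, arXiv:2512.23700.
\bibitem[OS]{OS} P. Ozsv\'ath and Z. Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008).
\bibitem[Par21]{P21} S. Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv:2106.03942.
\bibitem[Par26]{P26} S. Park, \emph{Flow loops and quantum groups}, arXiv:2605.21382.
\bibitem[PS]{PS} D. Passaro and L. San Mart\'in Su\'arez, \emph{Quantum invariants indexed by fibered faces of the Thurston polytope}, arXiv:2609.12311.
\bibitem[Roz1]{R98} L. Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin-Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).
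\bibitem[Roz2]{R99} L. Rozansky, \emph{A contribution of a $U(1)$-reducible connection to quantum invariants of links I: $R$-matrix and Burau representation}, arXiv:math/9806004.
\bibitem[Sar]{Sar} S. Sarkar, \emph{Maslov index formulas for Whitney $n$-gons}, J. Symplectic Geom. 9 (2011).
\bibitem[SS]{SS} M. Shub and D. Sullivan, \emph{Homology theory and dynamical systems}, Topology 14 (1975).
\bibitem[Wil]{Wil} S. Willetts, \emph{A unification of the ADO and colored Jones polynomials of a knot}, arXiv:2003.09854.
\end{thebibliography}

\end{document}
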